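\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=32mm,right=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{examp}{Example}[section]
\DeclareMathOperator{\Sal}{Sal}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{On the size of incomplete Kloosterman sums\\ below the P\'olya--Vinogradov range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be a prime and let $I$ be an interval of $H$ integers. The P\'olya--Vinogradov method detects cancellation in the incomplete Kloosterman sum
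\[
\sum_{x\in I}e\Big(\frac{ax+b\overline{x}}{p}\Big),\qquad p\nmid b,
\]
only when $H>\sqrt p$. We save a power of $p$ for $p^{5/11+\eps}\le H\le\sqrt p$, for every prime and uniformly in $a$ and $b$, provided that $I/p$ is not close to a rational number of small denominator. The same holds for sums of Sali\'e sums. Under the same condition, a positive proportion of the inverses of the elements of $I$ is equidistributed as soon as $H\ge p^{3/8+\eps}$. For $H\ge p^{6/13+\eps}$ this last statement holds for every interval. In particular, the hyperbola $xy\equiv b \pmod p$ meets every box with sides $p^{6/13+\eps}$ and $p^{1-\delta}$, for some $\delta=\delta(\eps)>0$.
\end{abstract}

\section{Introduction}
Consider a function $t:\F\to\mathbb{C}$ and an interval of integers
\[
I=\{X+1,\dots,X+H\}.
\]
The basic estimate for the sum of $t$ over $I$ comes from expanding the indicator function of $I$ in additive characters.

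\begin{thm}[P\'olya--Vinogradov bound, see \cite{FKMRRS}]
Let $K(y)=p^{-1/2}\sum_{x\in\F}t(x)e(xy/p)$. If $H<p$, then
\[
\Big|\sum_{x\in I}t(x)\Big|\le \|K\|_\infty\sqrt p\,\log 3p .
\]
\end{thm}

For $H\le\sqrt p$ this gives nothing. Shorter sums can be handled by the method of Burgess \cite{Bur} when $t$ is a multiplicative character, and by that of Weyl when $t$ is a polynomial phase. For which other functions, and on which intervals, can one go below $\sqrt p$?

\subsubsection*{Kloosterman sums, Sali\'e sums and main results}
We study this question for the following two functions, where $a\in\F$ and $b\in\F^\times$.
\begin{itemize}
\item[$i)$] \textit{The Kloosterman phase} $x\mapsto e((ax+b\overline x)/p)$. Here $\overline x$ is the inverse of $x$ modulo $p$, and multiples of $p$ are omitted from all sums of this function.
\item[$ii)$] \textit{The Sali\'e sum}
\[
x\mapsto \Sal(x,b;p):=\frac1{\sqrt p}\sum_{z\in\F^\times}\Big(\frac zp\Big)e\Big(\frac{xz+b\overline z}{p}\Big).
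\]
\end{itemize}
Hooley's Hypothesis $R^*$ \cite{Hoo} predicts square-root cancellation for the first function on every interval. The \emph{short sums conjecture} stated by Bonolis \cite{Bon} asks for much less, namely any power saving when $H$ is within a small power of $p$ of $\sqrt p$. Such an estimate is the missing input in his bounds for the moments of the maximum of incomplete Kloosterman sums; see also \cite{KS,ABL}.

Our results depend on the position of $I$ only through the quantity
\[
\lambda(I):=\min_{(k,q)\in\Z^2\setminus\{0\}}\max\Big(|q|,\ \frac{|qX-kp|}{H}\Big).
\]
Given $0<\eps\le 1/30$, we say that $I$ is \emph{$\eps$-generic} if
\[
H\le\sqrt p\qquad\text{and}\qquad \lambda(I)\ge \frac{p^{1+\eps}}{H^2}.
\]
The second condition says that $\|qX/p\|\ge p^\eps/H$ for all $1\le q<p^{1+\eps}/H^2$. For given $H$, it fails for a proportion $O(p^{1+2\eps}/H^3)$ of the residues $X$. In the ranges below it holds, for example, for $X=\lfloor p\sqrt2\rfloor$. Throughout the paper
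\[
\delta=\delta(\eps):=\eps^3/20000,
\]
and $p$ is large in terms of $\eps$.

\begin{thm}\label{thm:main}
Let $I$ be $\eps$-generic and $H\ge p^{5/11+\eps}$. For all $a\in\F$ and $b\in\F^\times$,
\[
\sum_{x\in I}e\Big(\frac{ax+b\overline x}{p}\Big)\ll_\eps Hp^{-\delta},
\qquad
\sum_{x\in I}\Sal(x,b;p)\ll_\eps Hp^{-\delta}.
\]
\end{thm}

This gives the short sums conjecture outside an explicit set of $O(p^{1/2+2\tau})$ starting points modulo $p$.

\begin{cor}\label{cor:short}
Let $0<\tau\le1/10$, and suppose that $\|qX/p\|\ge p^{-1/2+\tau}$ for all $1\le q\le p^\tau$. Then, for $p^{1/2-\tau/4}\le H\le p^{1/2+\tau/4}$, $a\in\F$ and $b\in\F^\times$,
\[
\sum_{x\in I}e\Big(\frac{ax+b\overline x}{p}\Big)\ll_\tau Hp^{-\delta(\tau/8)}.
\]
\end{cor}

If we ask for cancellation only on a positive proportion of the interval, we can either shorten the interval considerably or drop the condition on its position.

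\begin{thm}\label{thm:prop}
Assume one of the following:
\begin{itemize}
\item[$i)$] $H\ge p^{3/8+\eps}$ and $I$ is $\eps$-generic;
\item[$ii)$] $H\ge p^{6/13+\eps}$ and $I$ is arbitrary.
\end{itemize}
Then there is a function $w:I\to[0,1]$, vanishing at the multiples of $p$, such that for all $a\in\F$ and $b\in\F^\times$,
\[
\sum_{x\in I}w(x)\gg_\eps H,\qquad \sum_{x\in I}w(x)e\Big(\frac{ax+b\overline x}{p}\Big)\ll_\eps Hp^{-\delta}.
\]
\end{thm}

\begin{cor}\label{cor:box}
There is $c_\eps>0$ such that, in both cases of Theorem \ref{thm:prop} and for all $a\in\F$, $b\in\F^\times$,
\[
\Big|\sum_{x\in I}e\Big(\frac{ax+b\overline x}{p}\Big)\Big|\le(1-c_\eps)H.
\]
Moreover, for every interval $I'$ with $p^{1-\delta/2}\le|I'|\le p$,
\[
|\{(x,y)\in I\times I':\ xy\equiv b \bmod p\}|\ge c_\eps H|I'|/p.
\]
\end{cor}

For comparison, the Weil bound guarantees a solution of $xy\equiv b$ in a box only when its area is at least of order $p^{3/2}$.

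The proofs exploit multiplicative structure inside $I$. If $x\in I$ and $qx\equiv\alpha\beta \pmod p$, then
\begin{equation}\label{eq:product}
x+\beta j+\alpha i+qij\equiv \overline q\,(\alpha+qj)(\beta+qi)\pmod p .
\end{equation}
When $\alpha$, $\beta$ and $q$ are a little smaller than $H$, the left-hand side stays near $x$ for small $i,j$. Thus $I$ contains a product set, and on this set our sum is a bilinear form. There are about $H^4/p$ such sets. In Section \ref{sec:prop} we show that almost all of them give cancellation once $H^4/p>\sqrt p$, which explains the exponent $3/8$. In Section \ref{sec:cover} we show that they cover $I$ evenly once $H>p^{5/11}$.

\subsubsection*{Remarks and related works}
\begin{itemize}
\item[$i)$] We do not prove the short sums conjecture in full: Corollary \ref{cor:short} excludes, among others, the intervals starting at the origin. This restriction is inherent in the method. If $I=\{1,\dots,H\}$ and $H<\sqrt p$, a congruence $x_1x_2\equiv x_3x_4$ in $I$ is an equality, so a prime in $(H/2,H]$ lies in no product set with four distinct elements of the form $x_1,x_2,x_3,x_4$.
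\item[$ii)$] For intervals starting at the origin, the method of Karatsuba \cite{Kar}, developed by Korolev \cite{Kor} and by Bourgain and Garaev \cite{BG}, saves a power of $\log p$ in very short sums. For intervals in arbitrary position, Fouvry, Kowalski, Michel, Raju, Rivat and Soundararajan \cite{FKMRRS} obtain cancellation when $H/\sqrt p\to\infty$. Power savings below the square root are known for well-factorable moduli \cite{HB}, and over $\mathbb{F}_q[u]$ for large $q$ by work of Sawin and Shusterman \cite{SS}, whose introduction surveys the subject.
\item[$iii)$] Mean value estimates, such as that of Browning and Haynes \cite{BH}, show that few intervals have a large sum, but they do not say which ones. Our condition is explicit and does not depend on $a$ or $b$.
\item[$iv)$] Several of our tools are classical. Lemma \ref{lem:bil} is the double H\"older argument used for bilinear Kloosterman sums in \cite{Kar,Bou,BG}. The shifts in Lemma \ref{lem:shift} and the counting of roots in Lemma \ref{lem:avg} are in the spirit of Burgess \cite{Bur} and of Friedlander and Iwaniec \cite{FI}; the latter also appears in \cite{BG}. Section \ref{sec:cover} uses Linnik's dispersion method with one factor of the modulus kept outside the square, as in \cite{BFI}.
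\end{itemize}

\subsection{Notation and statement of the main results}
We write $e(z)=e^{2\pi iz}$ and $e_p(z)=e(z/p)$. The distance from $z$ to the nearest integer is $\|z\|$, and $\tau(n)$ is the number of divisors of $n$. The method applies to all monomials that are not polynomials.

\begin{defn}
Let $\nu=\nu_1/\nu_2$ be a rational number in lowest terms, with $\nu_2\ge1$, which is not a non-negative integer. A function $t:\Z\to\mathbb{C}$ is \emph{of type $\nu$} if
\[
t(x)=\chi(x)e(\theta x)\sum_{\substack{y\in\F^\times\\ y^{\nu_2}=b'x}}e_p(by^{\nu_1})
\]
for some Dirichlet character $\chi$ modulo $p$, some $\theta\in\mathbb{R}$ and some $b,b'\in\F^\times$.
\end{defn}

Such a function is bounded by $\nu_2$ and vanishes at the multiples of $p$.

\begin{examp}
The Kloosterman phase is of type $-1$, and so are its twists by Dirichlet characters. For $p\nmid x$, Sali\'e's formula \cite[Lemma 12.4]{IK} gives $\Sal(x,b;p)=\kappa\sum_{y^2=bx}e_p(2y)$, where $|\kappa|=1$ and $\kappa$ is independent of $x$. The last sum is of type $1/2$.
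\end{examp}

A generic interval contains no multiple of $p$, since otherwise $\lambda(I)\le1$. Hence Theorems \ref{thm:main} and \ref{thm:prop} are special cases of the next two statements. From now on, implied constants and the lower bound on $p$ may depend on $\eps$ and $\nu$.

\begin{thm}\label{thm:genmain}
If $I$ is $\eps$-generic and $H\ge p^{5/11+\eps}$, then every $t$ of type $\nu$ satisfies
\[
\sum_{x\in I}t(x)\ll Hp^{-\delta}.
\]
\end{thm}

\begin{thm}\label{thm:genprop}
Suppose either that $I$ is $\eps$-generic and $H\ge p^{3/8+\eps}$, or that $\nu=-1$ and $H\ge p^{6/13+\eps}$. Then there is $w:I\to[0,1]$, vanishing at the multiples of $p$, such that for every $t$ of type $\nu$,
\[
\sum_{x\in I}w(x)\gg H,\qquad\sum_{x\in I}w(x)t(x)\ll Hp^{-\delta}.
\]
\end{thm}

Put $\eta=\eps/10$, so that $\delta=\eta^3/20$. For $\rho=(k,q)\in\Z^2$ we set
\[
\omega=\frac{qX-kp}{H},\qquad |\rho|=\max(|q|,|\omega|),\qquad g(\rho)=\gcd(k,q),
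\]
and
\[
u_\rho(x)=qx-kp=H\omega+q(x-X).
\]
The points $(q,\omega)$ form a lattice of covolume $p/H$, whose first minimum is $\lambda(I)$.

\section{Proof of Theorem \ref{thm:genprop}}\label{sec:prop}
We may assume that $H\le\sqrt p$. Indeed, a longer interval can be cut into pieces of length between $\sqrt p/3$ and $\sqrt p$, and $6/13+\eps<1/2$.

\subsubsection*{First step: bilinear forms with short variables}
Fix representatives, including $1$, for the cosets of the $\nu_2$-th powers in $\F^\times$. Write each $x\in\F^\times$ as $x=\gamma(x)y(x)^{\nu_2}$ with $\gamma(x)$ a representative, and put $\sigma(x)=y(x)^{\nu_1}$. For $\nu=-1$ we have $\sigma(x)=\overline x$. In general, for $x_0,x_1,x_2\in\F^\times$,
\begin{equation}\label{eq:split}
\sum_{y^{\nu_2}=b'x_0x_1x_2}e_p(by^{\nu_1})=\sum_{z^{\nu_2}=b'x_0\gamma(x_1)\gamma(x_2)}e_p\big(bz^{\nu_1}\sigma(x_1)\sigma(x_2)\big).
\end{equation}
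For $r\in\F$, let $J^{2m}E_m(r,J)$ be the number of solutions of
\begin{equation}\label{eq:energy}
\sigma(r+j_1)+\dots+\sigma(r+j_m)=\sigma(r+j_{m+1})+\dots+\sigma(r+j_{2m})
\end{equation}
with $1\le j_1,\dots,j_{2m}\le J$. Here and below, indices at which $\sigma$ is undefined are omitted.

\begin{lem}\label{lem:bil}
Let $b\in\F^\times$, $r,s\in\F$, $\phi\in\mathbb{R}$ and $|\xi_j|,|\zeta_i|\le1$. Put
\[
S=\frac1{JB}\sum_{1\le j\le J}\sum_{1\le i\le B}\xi_j\zeta_i\,e(\phi ij)\,e_p\big(b\sigma(r+j)\sigma(s+i)\big).
\]
Then $|S|^{2mn}\le nBp\,E_m(r,J)E_n(s,B)$ for all positive integers $m,n$.
\end{lem}
\begin{proof}
Let $B^n\mu(h,z)$ be the number of $(i_1,\dots,i_n)\in[1,B]^n$ with $i_1+\dots+i_n=h$ and $\sigma(s+i_1)+\dots+\sigma(s+i_n)=z$. Then $\sum\mu\le1$ and $\sum\mu^2\le E_n(s,B)$. Apply H\"older's inequality in $j$ and expand the $n$-th power. For suitable $|\xi'_j|=1$ this gives
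\[
|S|^n\le\sum_{1\le h\le nB}\sum_{z\in\F}\mu(h,z)|T(h,z)|,\qquad
T(h,z)=\frac1J\sum_{j\le J}\xi'_je(\phi hj)e_p\big(bz\sigma(r+j)\big).
\]
By orthogonality, $\sum_z|T(h,z)|^{2m}\le pE_m(r,J)$ for each $h$. A second application of H\"older's inequality gives
\[
|S|^{2mn}\le\Big(\sum\mu\Big)^{2m-2}\Big(\sum\mu^2\Big)\sum_{h,z}|T(h,z)|^{2m},
\]
and the lemma follows.
\end{proof}

For the rest of this section we fix
\[
B=\lfloor p^\eta\rfloor,\qquad n=\lceil2/\eta\rceil\le3/\eta ,
\]
so that $B^n\ge p$.

\begin{lem}\label{lem:avg}
We have $\sum_{r\in\F}E_n(r,B)\ll1$.
\end{lem}
\begin{proof}
There are $O(B^n)$ tuples $(j_1,\dots,j_{2n})$ in which no value occurs exactly once. They contribute $O(pB^{-n})=O(1)$. It is therefore enough to show that, if a value $j_*$ occurs exactly once, then \eqref{eq:energy} with $m=n$ holds for $O(1)$ values of $r$.

Fix the representatives $\gamma_h=\gamma(r+j_h)$, which can be done in $O(1)$ ways. Let $R$ be an indeterminate and form the product of
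\[
Y_1^{\nu_1}+\dots+Y_n^{\nu_1}-Y_{n+1}^{\nu_1}-\dots-Y_{2n}^{\nu_1}
\]
over all solutions $(Y_h)$ of the equations $\gamma_hY_h^{\nu_2}=R+j_h$. This is a Laurent polynomial of bounded degree in the $R+j_h$, and it vanishes at each $r$ under consideration. It is not the zero element of $\F(R)$. Indeed, in each factor the term belonging to $j_*$ has valuation $\nu$ at $R=-j_*$, while the other terms are power series in $R+j_*$, and $\nu$ is not a non-negative integer.
\end{proof}

\subsubsection*{Second step: product sets inside an interval}
Let $\rho=(k,q)$ with $q\ge1$. Define
\[
\Sigma_\rho(A)=\sup_t\sum_{\substack{A<\alpha\le2A\\(\alpha,q)=1}}\Big|\sum_{\substack{x\in I\\ \alpha\mid u_\rho(x)}}t(x)\Big|,
\]
where $t$ runs over the functions of type $\nu$. Let $\mathcal T_\rho$ be the set of $(\alpha,\beta)\in\Z^2$ such that $A<\alpha\le2A$, $(\alpha,q)=1$ and $\alpha\beta=u_\rho(x)$ for some $x\in I$.

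\begin{lem}\label{lem:shift}
Let $\Gamma\ge1$ and $|\rho|\le2\Gamma$. Let $m,J,C$ be positive integers with
\[
J\Gamma\le Ap^{-\eta},\qquad ABC\le Hp^{-\eta}.
\]
Then
\[
\Sigma_\rho(A)\ll Hp^{-\eta}+\frac1C\sum_{1\le c\le C}\ \sum_{(\alpha,\beta)\in\mathcal T_\rho}\min\Big(1,\ Bp\,E_m(\alpha\overline q,J)\,E_n(\beta\overline{cq},B)\Big)^{\frac1{2mn}}.
\]
\end{lem}
\begin{proof}
Let $\mathcal Z$ be the set of all $(\alpha,\beta)\in\Z^2$ with $(\alpha,q)=1$ for which $x=(\alpha\beta+kp)/q$ is an integer. We have to bound the sum over $\mathcal T_\rho\subset\mathcal Z$ of $F(\alpha,\beta)=\xi_\alpha t(x)$, where $|\xi_\alpha|\le1$.

For $j\le J$, $i\le B$ and $c\le C$, the translation $(\alpha,\beta)\mapsto(\alpha+qj,\beta+cqi)$ permutes $\mathcal Z$ and replaces $x$ by
\[
x_{ij}=x+\beta j+c\alpha i+cqij .
\]
On $\mathcal T_\rho$ we have $|\beta|\le4\Gamma H/A$. Hence the translation moves $x$ by $O(Hp^{-\eta})$ and $\alpha$ by $O(Ap^{-\eta})$. For given $\alpha$, the integer $x$ lies in a single class modulo $\alpha$, and $p^\eta\le A\le Hp^{-\eta}$. So only $O(Hp^{-\eta})$ elements leave $\mathcal T_\rho$, and
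\[
\sum_{\mathcal T_\rho}F(\alpha,\beta)=\frac1C\sum_{c\le C}\sum_{\mathcal T_\rho}\frac1{JB}\sum_{j\le J}\sum_{i\le B}\xi_{\alpha+qj}\,t(x_{ij})+O(Hp^{-\eta}).
\]
As in \eqref{eq:product}, we have $x_{ij}\equiv cq(r+j)(s+i)\pmod p$ with $r=\alpha\overline q$ and $s=\beta\overline{cq}$; note that $c,q<p$. The factor $\chi(x_{ij})e(\theta x_{ij})$ is a function of $i$ times a function of $j$ times $e(\theta cqij)$. Sort $j$ and $i$ according to $\gamma(r+j)$ and $\gamma(s+i)$, and use \eqref{eq:split}. The average over $i,j$ becomes a sum of at most $\nu_2^3$ forms $S$ as in Lemma \ref{lem:bil}. We bound each of them by that lemma or by $1$.
\end{proof}

\subsubsection*{Third step: generic intervals}
Assume that $I$ is $\eps$-generic and $H\ge p^{3/8+\eps}$. Set
\begin{equation}\label{eq:par}
\Gamma=Hp^{-5\eta},\qquad G=\frac{\Gamma^2H}{p}=H^3p^{-1-10\eta}\ge p^{1/8}.
\end{equation}
Let $\rho_1,\rho_2$ be a basis of $\Z^2$ realizing the successive minima $\lambda_1\le\lambda_2$ of the norm $|\cdot|$. Minkowski's second theorem gives $p/(2H)\le\lambda_1\lambda_2\le p/H$, so $\lambda_2\le Hp^{-\eps}$. With $S_i=\Gamma/\lambda_i$ we therefore have
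\begin{equation}\label{eq:S}
S_1\ge S_2\ge p^\eta,\qquad S_1S_2\asymp G .
\end{equation}
The line $\mathbb R\rho_1$ meets at most one of the two squares defined by $\Gamma\le q\le2\Gamma$ and $\Gamma\le\pm\omega\le2\Gamma$. Choose a sign for which it misses the square, and let $\mathcal P$ be the set of $\rho\in\Z^2$ in that square. Fix a smooth $W_0\ge0$ supported in $[1,2]$ with integral $1$, and put
\[
W(\rho)=W_0(q/\Gamma)W_0(\pm\omega/\Gamma).
\]
Let $\widehat W$ be the Fourier transform of $(s_1,s_2)\mapsto W(s_1\rho_1+s_2\rho_2)$.

\begin{lem}\label{lem:lattice}
With this notation:
\begin{itemize}
\item[$i)$] $\widehat W(\xi_1,\xi_2)\ll_NG(1+S_1|\xi_1|)^{-N}(1+S_2|\xi_2|)^{-N}$ for every $N$;
\item[$ii)$] $G_0:=\sum_\rho W(\rho)\asymp G$ and $|\mathcal P|\asymp G$;
\item[$iii)$] $\sum_{\rho\in\mathcal P}g(\rho)\ll G\log p$, and only $O(Gp^{-\eta})$ elements of $\mathcal P$ have $g(\rho)>p^\eta$.
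\end{itemize}
\end{lem}
\begin{proof}
In the coordinates $(q,\omega)$, the matrix with columns $\rho_1/\lambda_1$ and $\rho_2/\lambda_2$ has entries at most $1$ and determinant at least $1$ in absolute value. So $W$ is a function of $(s_1/S_1,s_2/S_2)$ with bounded support and bounded derivatives. This gives $(i)$. Since $\widehat W(0)=G$, Poisson summation and \eqref{eq:S} give $G_0=G+O(1)$, and hence $|\mathcal P|\gg G$.

The number of $\rho\notin\Z\rho_1$ with $|\rho|\le T$ is zero if $T<\lambda_2$, and is $O(T^2/(\lambda_1\lambda_2))$ otherwise. By our choice of sign, it follows that for every $g\ge1$ only $O(G/g^2)$ elements of $\mathcal P$ are divisible by $g$. This gives the rest of $(ii)$, and $(iii)$.
\end{proof}

\begin{prop}\label{prop:generic}
If $\Gamma p^{2\eta}\le A\le\Gamma p^{3\eta}$, then
\[
\sum_{\rho\in\mathcal P}\Sigma_\rho(A)\ll GHp^{-\eta^3/18}.
\]
\end{prop}
\begin{proof}
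Apply Lemma \ref{lem:shift} with $J=B$, $C=1$ and $m=n$. Let
\[
\mathcal R=\{r\in\F:\ E_n(r,B)>p^{-1/2-\eta}\}.
\]
Lemma \ref{lem:avg} gives $|\mathcal R|\ll p^{1/2+\eta}$. We have $|\mathcal T_\rho|\ll H$, so there are $O(GH)$ triples $(\rho,\alpha,\beta)$ in all. Each triple with $\alpha\overline q,\beta\overline q\notin\mathcal R$ contributes at most $p^{-\eta/(2n^2)}\le p^{-\eta^3/18}$. There are $O(GHp^{-\eta})$ triples with $g(\rho)>p^\eta$. We count the remaining triples. Note that $q$ determines $\rho\in\mathcal P$, because $p/H>\Gamma$.

Since $4A\Gamma<p$ and $(\alpha,q)=1$, the residue $\alpha\overline q$ determines $\alpha$ and $q$. There are then $O(H/A)=O(p^{3\eta})$ choices for $\beta$.

Similarly, since $|\beta|\le4Hp^{-2\eta}$, the residue $\beta\overline q$ determines the rational number $\beta/q$. The number $(\beta,q)$ divides $kp$, hence $g(\rho)$, so it is at most $p^\eta$. This leaves at most $p^\eta$ choices for the pair $\beta,q$. The congruence $\alpha\beta\equiv-kp\pmod q$ then leaves $O(p^\eta A/\Gamma)=O(p^{4\eta})$ choices for $\alpha$.

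Thus $O(p^{1/2+6\eta})$ triples remain. This is acceptable, because $GH=H^4p^{-1-10\eta}\ge p^{1/2+30\eta}$.
\end{proof}

\subsubsection*{Fourth step: intervals close to a rational number}
When $I$ is not generic, we work with the single vector $\rho_1$ and with longer shifts. We use the following result of Bourgain and Garaev \cite[Lemma 6]{BG}: for fixed $m$ and uniformly in $z\in\mathbb C$, the equation
\begin{equation}\label{eq:BG}
\frac1{z+j_1}+\dots+\frac1{z+j_m}=\frac1{z+j_{m+1}}+\dots+\frac1{z+j_{2m}}
\end{equation}
has at most $J^{m+o(1)}$ solutions in positive integers $j_1,\dots,j_{2m}\le J$.

\begin{prop}\label{prop:rational}
Let $\nu=-1$ and $H\ge p^{6/13+\eps}$, and suppose that $\lambda:=\lambda(I)<p^{1+\eps}/H^2$. Let $\rho=(k,q)$ satisfy $|\rho|=\lambda$ and $q\ge0$. Then $q\ge1$, and
\[
\Sigma_\rho(A)\ll Hp^{-\eta^3/18}\qquad\text{for}\qquad (p\lambda)^{1/7}p^{-2\eta}\le A\le(p\lambda)^{1/7}p^{-\eta}.
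\]
\end{prop}
\begin{proof}
We have $1\le\lambda\le p^{1/13}<p/H$, so $q\neq0$. By minimality $g(\rho)=1$. Also $p^{1/8}\le A\le p^{2/13}$ and $A/\lambda\ge p^{1/13-2\eta}$. We apply Lemma \ref{lem:shift} with $\lambda$ in place of $\Gamma$ and
\[
m=4,\qquad J=\lfloor Ap^{-\eta}/\lambda\rfloor,\qquad C=\lfloor Hp^{-2\eta}/A\rfloor .
\]

Consider a solution counted by $E_4(\alpha\overline q,J)$, and put $\alpha_h=\alpha+qj_h\le3A$. Then $p$ divides the integer
\[
\frac{\alpha_1\cdots\alpha_8}{q}\sum_{h=1}^4\Big(\frac1{\alpha_h}-\frac1{\alpha_{h+4}}\Big)=\sum_{h=1}^4(j_{h+4}-j_h)\prod_{h'\ne h,h+4}\alpha_{h'} .
\]
This integer is $O(JA^6)=O(p^{1-8\eta})$, so it vanishes. Hence \eqref{eq:BG} holds with $z=\alpha/q$, and $E_4(\alpha\overline q,J)\ll p^\eta J^{-4}$. Now let
\[
\mathcal R=\{s\in\F:\ E_n(s,B)>J^4p^{-1-3\eta}\},\qquad\text{so that}\qquad|\mathcal R|\ll p^{1+3\eta}J^{-4}.
\]
The terms with $\beta\overline{cq}\notin\mathcal R$ contribute $O(Hp^{-\eta/(8n)})$ in Lemma \ref{lem:shift}, which is acceptable.

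On $\mathcal T_\rho$ we have $|\beta|\le Y:=2\lambda H/A\le H$. If $|\beta|\le Yp^{-\eta}$, then $|u_\rho(x)|\le4\lambda Hp^{-\eta}$. When $q\ge\lambda/2$, this confines $x$ to an interval of length $O(Hp^{-\eta})$. When $q<\lambda/2$ it is impossible, since then $|\omega|=\lambda$. So these pairs contribute $O(Hp^{-\eta})$.

Every other $\beta$ is coprime to $q$ and determines $x$ modulo $\beta$. It therefore belongs to $O(Hp^\eta/Y)$ pairs of $\mathcal T_\rho$. Since $2YC\le4\lambda H^2/A^2<p$, the residue $\beta\overline{cq}$ determines the rational number $\beta/c$. Distinguishing whether or not $(\beta,c)\le p^{2\eta}$, we find that $O(|\mathcal R|p^{2\eta}+YCp^{-2\eta})$ pairs $\beta,c$ have $\beta\overline{cq}\in\mathcal R$. Their contribution is
\[
\ll Hp^{-\eta}\Big(1+\frac{p^{1+7\eta}}{YCJ^4}\Big).
\]
This is $O(Hp^{-\eta})$, because $\frac{12}{13}+\frac27-\frac{19}{91}=1$ and hence
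\[
YCJ^4\asymp H^2A^2\lambda^{-3}p^{-6\eta}\ge H^2p^{2/7-10\eta}\lambda^{-19/7}\ge p^{1+10\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genprop}]
Let $h$ be the integer with $2^h\le p^\eta<2^{h+1}$. If $I$ is $\eps$-generic, put $A_0=\Gamma p^{2\eta}$. By Proposition \ref{prop:generic} and Lemma \ref{lem:lattice}$(ii)$, some $\rho\in\mathcal P$ satisfies
\begin{equation}\label{eq:goodrho}
\sum_{0\le j<h}\Sigma_\rho(2^jA_0)\ll Hp^{-\eta^3/18}\log p\ll Hp^{-\delta}.
\end{equation}
Otherwise, Proposition \ref{prop:rational} provides a $\rho$ satisfying \eqref{eq:goodrho} with $A_0=(p\lambda)^{1/7}p^{-2\eta}$. In both cases $A_0\ge\max(q,p^{1/8})$ and $2^hA_0\le H$, and $|u_\rho(x)|<p$ on $I$. Put $w(x)=0$ if $p\mid x$, and otherwise
\[
w(x)=\tfrac18\,|\{\alpha\text{ prime}:\ A_0<\alpha\le2^hA_0,\ \alpha\mid u_\rho(x)\}|.
\]
Then $0\le w\le1$, and \eqref{eq:goodrho} bounds $\sum w(x)t(x)$. Each such $\alpha$ divides $u_\rho(x)$ for at least $H/(2\alpha)$ elements of $I$, so Mertens' theorem gives $\sum w(x)\gg H$.
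\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:box}]
For the first claim, write $1=w+(1-w)$ and bound the sum with weight $1-w$ trivially. For the second, give the point $b\overline x/p\in\mathbb R/\Z$ a mass proportional to $w(x)$. By the Erd\H os--Tur\'an inequality, the resulting probability measure has discrepancy $O(p^{-\delta}\log p)$.
\end{proof}

\section{Coverings}\label{sec:cover}
In this section $I$ is $\eps$-generic and $H\ge p^{5/11+\eps}$. We keep $\Gamma$, $G$, $\mathcal P$ and $W$ from the third step above, and release the letters $m,n,c,Y$. Put
\[
D=Gp^{-\eta},\qquad L=\frac{\Gamma p^{2\eta}}{D}=\frac{p^{1+8\eta}}{H^2}.
\]
Then $L\ge p^{8\eta}$ and $2L<D<H/2$. Let $\mathcal D$ and $\mathcal L$ be the sets of primes in $(D,2D]$ and $(L,2L]$. We will show that the weight
\[
\Omega(x)=\sum_{\rho}W(\rho)\sum_{d\in\mathcal D}\sum_{\ell\in\mathcal L}\one_{d\ell\mid u_\rho(x)}
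\]
is almost constant on $I$.

\subsubsection*{The auxiliary lemmas}
We use the Weil bound in the form $|S(a,b;c)|\le\tau(c)(a,b,c)^{1/2}c^{1/2}$, where $S(a,b;c)$ is the complete Kloosterman sum modulo $c$; see \cite[Corollary 11.12]{IK}.

\begin{lem}\label{lem:weil}
For all integers $c\ge1$ and $n,h,h'$,
\[
\Big|\sum_{\substack{y,z\bmod c\\ yz\equiv n\bmod c}}e\Big(\frac{hy+h'z}{c}\Big)\Big|\le\tau(c)^2c^{1/2}(h,c)^{1/2}(n,c)^{1/2}.
\]
\end{lem}
\begin{proof}
Group the terms according to $g=(z,c)$, which must divide $n$. If $z=gz_1$, then $z_1$ is a unit modulo $c/g$, and $yz_1\equiv n/g\pmod{c/g}$. The sum over the $g$ values of $y$ vanishes unless $g\mid h$. In that case the group contributes $gS(hn/g^2,h';c/g)$. Finally $(hn/g^2,c/g)\le(h,c)(n,c)/g^2$.
\end{proof}

Let $\varphi_\ell(v)=\one_{\ell\mid v}-1/\ell$. For every positive integer $d$ put
\[
Z_d(x)=\sum_{\rho:\ d\mid u_\rho(x)}W(\rho)\sum_{\ell\in\mathcal L}\varphi_\ell\Big(\frac{u_\rho(x)}d\Big).
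\]

\begin{lem}\label{lem:var}
We have
\[
\sum_{D<d\le2D}\ \sum_{x\in I}Z_d(x)^2\ll GHp^{\eta/3}.
\]
\end{lem}
\begin{proof}
Fix smooth non-negative functions $U$ and $V$, supported in $[1/2,3]$ and $[-1,2]$, with $U\ge\one_{[1,2]}$ and $V\ge\one_{[0,1]}$. Insert them and open the square. The sum is at most
\begin{equation}\label{eq:open}
\sum_{\rho,\rho',d,x}W(\rho)W(\rho')U\Big(\frac dD\Big)V\Big(\frac{x-X}H\Big)\sum_{\ell,\ell'\in\mathcal L}\varphi_\ell(v)\varphi_{\ell'}(v'),
\end{equation}
where $\rho=(k,q)$, $\rho'=(k',q')$, and we sum over the quadruples for which
\[
v=u_\rho(x)/d,\qquad v'=u_{\rho'}(x)/d
\]
are integers. These integers are less than $p$ in absolute value. They are non-zero, since otherwise $p\mid x$ and $\lambda(I)\le2$. In particular $\sum_\ell|\varphi_\ell(v)|\ll\log p$, and likewise for $v'$.

We have $q'u_\rho(x)-qu_{\rho'}(x)=(k'q-kq')p$ and $k'u_\rho(x)-ku_{\rho'}(x)=(k'q-kq')x$. As $p\nmid d$, there is an integer $m$ such that
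\begin{equation}\label{eq:minors}
k'q-kq'=md,\qquad q'v-qv'=mp,\qquad k'v-kv'=mx.
\end{equation}
Since $k'q-kq'=(q'\omega-q\omega')H/p\ll G$, we have $m\ll p^\eta$.

\medskip\noindent\textit{Degenerate terms.}
For given $\rho$, the divisor bound leaves $Hp^{o(1)}$ pairs $(d,x)$. Given also $m$, the vector $\rho'$ lies on a line parallel to $\rho$, which contains $O(g(\rho))$ points of $\mathcal P$. By Lemma \ref{lem:lattice}$(iii)$, each value of $m$ comes from at most $GHp^{o(1)}$ quadruples. So the terms with $m=0$ contribute at most $GHp^{o(1)}$.

Let $m\neq0$. No prime of $\mathcal L$ divides $mp$. By \eqref{eq:minors}, no such prime divides both $v$ and $v'$, or both $v$ and $q$. Hence the pairs $\ell,\ell'$ with $\ell=\ell'$ or $\ell\mid q$ contribute $O((\log p)^2/L)$ for each quadruple, and $O(GH)$ in total.

\medskip\noindent\textit{Reduction to a counting problem.}
Fix $\rho$, $m\ne0$, and $\ell,\ell'$ with $\ell\nmid q\ell'$. Let $\mathcal E$ be the remaining sum over $(\rho',d,x)$ in \eqref{eq:open}, without the factor $W(\rho)$. We claim that
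\begin{equation}\label{eq:claim}
\mathcal E\ll p^{13\eta}(\Gamma L)^{1/2}.
\end{equation}
This proves the lemma, since summing over $\rho,m,\ell,\ell'$ gives
\[
Gp^{14\eta}L^{5/2}\Gamma^{1/2}\le GHp^{34\eta}\Big(\frac{p^5}{H^{11}}\Big)^{1/2}\le GHp^{-21\eta}.
\]

We take $(k',q',v)\in\Z^3$ as variables and define $d,v',x$ by \eqref{eq:minors}. Then $qx-kp=dv$ and $q'x-k'p=dv'$ hold identically. So $\mathcal E$ is a sum over the triples for which $d,v',x$ are integers, which we call admissible. The weight is
\[
F(k',q',v)=W(\rho')U\Big(\frac dD\Big)V\Big(\frac{dv-H\omega}{qH}\Big).
\]
For $f\in\{1,\ell\}$ and $f'\in\{1,\ell'\}$, let $\mathcal N(f,f')$ be the sum of $F$ over the admissible triples with $f\mid v$ and $f'\mid v'$. Then
\[
\mathcal E=\Big(\mathcal N(\ell,\ell')-\frac{\mathcal N(1,\ell')}{\ell}\Big)-\frac1{\ell'}\Big(\mathcal N(\ell,1)-\frac{\mathcal N(1,1)}{\ell}\Big).
\]
It therefore suffices to show that
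\begin{equation}\label{eq:N}
\mathcal N(f,f')=\frac{\mathcal M(f')}{f}+O\big(p^{13\eta}(\Gamma L)^{1/2}\big)
\end{equation}
for some $\mathcal M(f')$ independent of $f$.

Put $c=|m|qf'$, so that $(f,c)=1$, and write $v=fy$. Let $F_f(k',q',y)=F(k',q',fy)$. Let $P_f(k',q',y)$ be $1$ if $(k',q',fy)$ is admissible with $f'\mid v'$, and $0$ otherwise. This function has period $|m|$ in $k'$, and period $c$ in $q'$ and in $y$. Poisson summation gives
\begin{equation}\label{eq:poisson}
\mathcal N(f,f')=\sum_{h_1,h_2,h\in\Z}\widehat P_f(h_1,h_2,h)\,\widehat F_f\Big(\frac{h_1}{|m|},\frac{h_2}c,\frac hc\Big),
\end{equation}
where $\widehat P_f(h_1,h_2,h)$ is the mean value of $P_f(k',q',y)\,e(h_1k'/|m|+(h_2q'+hy)/c)$ over a period.

When $h=0$, the factor $\widehat P_f$ is independent of $f$, because $(f,c)=1$, and $\widehat F_f=\widehat F_1/f$. These terms give the main term in \eqref{eq:N}. It remains to bound the terms with $h\neq0$.

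\medskip\noindent\textit{The arithmetic factor.}
Once $v'$ is an integer, the integrality of $d$ and $x$ depends only on $k',q',y,v'$ modulo $m$. Fix $k',q',y$ modulo $m$, and fix the class $v_0'$ of $v'$ modulo $mf'$, where $f'\mid v_0'$. This writes $P_f$ as a sum of at most $m^4$ indicator functions of systems
\[
k'\equiv k_0,\quad q'\equiv q_0,\quad y\equiv y_0\pmod m,\qquad fq'y\equiv n\pmod c,
\]
with $n=mp+qv_0'$. Here $(n,qf')=(mp,qf')\le|m|$, so $(n,c)\le m^2$.

Detect the conditions on $q'$ and $y$ modulo $m$ by additive characters. This shifts $h_2$ and $h$ by multiples of $qf'$, and $(h+jqf',c)\le|m|(h,c)$ for every $j$. Lemma \ref{lem:weil} now gives
\begin{equation}\label{eq:Phat}
|\widehat P_f(h_1,h_2,h)|\le|m|^5\tau(c)^2c^{-3/2}(h,c)^{1/2}.
\end{equation}

\medskip\noindent\textit{The analytic factor.}
Put $Y=\Gamma H/D$ and $(a_1,a_2,a_3)=(q'/\Gamma,\omega'/\Gamma,v/Y)$. Then
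\[
\frac dD=\frac{p^\eta}{m}\cdot\frac{a_1\omega-a_2q}{\Gamma},\qquad
\frac{dv-H\omega}{qH}=\frac\Gamma q\cdot\frac dD\,a_3-\frac\omega q .
\]
So $F=\Phi(a_1,a_2,a_3)$, where $\Phi$ is supported in a fixed box and its derivatives of order $j$ are $O_j(p^{j\eta})$. Hence
\[
\widehat\Phi(z_1,z_2,z_3)\ll p^{6\eta}\prod_{i=1}^3(1+|z_i|)^{-2}.
\]
Since $k'=(q'X-H\omega')/p$, a change of variables gives
\[
\widehat F_f(\xi_1,\xi_2,\xi_3)=\frac{GY}f\,\widehat\Phi\Big(\Gamma\xi_2+\frac{\Gamma X}p\xi_1,\ -\frac{\Gamma H}p\xi_1,\ \frac Yf\xi_3\Big).
\]

Insert this and \eqref{eq:Phat} in \eqref{eq:poisson}. As $c\ge\Gamma$ and $p\ge\Gamma H$, summing the first decay factor over $h_2$ gives $O(c/\Gamma)$, and then summing the second over $h_1$ gives $O(|m|p/(\Gamma H))$. For the third we have
\[
\sum_{h\neq0}(h,c)^{1/2}\Big(1+\frac{|h|Y}{fc}\Big)^{-2}\ll\sum_{g\mid c}g^{1/2}\frac{fc}{gY}\le\tau(c)\frac{fc}Y .
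\]
Recall that $G=\Gamma^2H/p$. The terms with $h\neq0$ therefore contribute
\[
\ll|m|^5\tau(c)^3c^{-3/2}p^{6\eta}\cdot\frac{GY}f\cdot\frac c\Gamma\cdot\frac{|m|p}{\Gamma H}\cdot\frac{fc}Y=m^6\tau(c)^3p^{6\eta}c^{1/2}.
\]
Since $m\ll p^\eta$ and $c\ll p^\eta\Gamma L$, this proves \eqref{eq:N}, and hence \eqref{eq:claim}.
\end{proof}

\subsubsection*{Proof of Theorem \ref{thm:genmain}}
Put
\[
\kappa=\sum_{\ell\in\mathcal L}\frac1\ell,\qquad \Omega_0=\kappa\,G_0\sum_{d\in\mathcal D}\frac1d\asymp\frac G{(\log p)^2}.
\]

\begin{prop}\label{prop:cover}
We have $\sum_{x\in I}|\Omega(x)-\Omega_0|\ll GHp^{-\eta/3}$.
\end{prop}
\begin{proof}
Let $\Delta_d(x)=\sum_\rho W(\rho)\one_{d\mid u_\rho(x)}-G_0/d$. Then
\[
\Omega(x)-\Omega_0=\sum_{d\in\mathcal D}Z_d(x)+\kappa\sum_{d\in\mathcal D}\Delta_d(x).
\]
By Lemma \ref{lem:var} and the Cauchy--Schwarz inequality, the first sum contributes
\[
\ll(DH\cdot GHp^{\eta/3})^{1/2}=GHp^{-\eta/3}.
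\]
For the second, put $\mathbf u(x)=(u_{\rho_1}(x),u_{\rho_2}(x))$. Orthogonality and Poisson summation give
\[
\Delta_d(x)=\frac1d\sum_{a=1}^{d-1}\ \sum_{\substack{\mathbf n\in\Z^2\\ \mathbf n\equiv a\mathbf u(x)\bmod d}}\widehat W\Big(\frac{\mathbf n}d\Big).
\]
The vector $\mathbf u(x)$ is the image of $(-p,x)$ under a fixed unimodular matrix, and $d$ is a prime different from $p$. So the classes $a\mathbf u(x)$ are distinct as $a$ and $x \bmod d$ vary. Lemma \ref{lem:lattice}$(i)$ and \eqref{eq:S} yield
\[
\sum_{x\bmod d}|\Delta_d(x)|\le\frac1d\sum_{\mathbf n\in\Z^2}\Big|\widehat W\Big(\frac{\mathbf n}d\Big)\Big|\ll\frac Gd\Big(1+\frac d{S_1}\Big)\Big(1+\frac d{S_2}\Big)\ll Gp^{-\eta}.
\]
Each class modulo $d$ contains $O(H/d)$ elements of $I$, so the second sum contributes $O(GHp^{-\eta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genmain}]
By Proposition \ref{prop:cover},
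\[
\Omega_0\sum_{x\in I}t(x)=\sum_{\rho\in\mathcal P}W(\rho)\sum_{d\in\mathcal D}\sum_{\ell\in\mathcal L}\ \sum_{\substack{x\in I\\ d\ell\mid u_\rho(x)}}t(x)+O(GHp^{-\eta/3}).
\]
By Lemma \ref{lem:lattice}$(iii)$ and the divisor bound, the vectors with $g(\rho)>p^\eta$ contribute $O(GHp^{-\eta/2})$. For the other vectors, $d\ell\mid u_\rho(x)$ forces $(d\ell,q)=1$, because a common prime factor would also divide $k$. The products $\alpha=d\ell$ are distinct and lie in $(\Gamma p^{2\eta},4\Gamma p^{2\eta}]$. Applying Proposition \ref{prop:generic} with $A=\Gamma p^{2\eta}$ and with $A=2\Gamma p^{2\eta}$, we obtain
\[
\sum_{x\in I}t(x)\ll Hp^{-\eta^3/18}(\log p)^2\ll Hp^{-\delta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:short}]
Put $\eps=\tau/8$ and $H_0=\lceil p^{1/2-\tau/4}\rceil$. Cut $I$ into intervals $\{X'+1,\dots,X'+H'\}$ with $H_0\le H'<2H_0$. Since $3\tau/8<1/22$, we have $p^{5/11+\eps}\le H'\le\sqrt p$. Let $Q=p^{1+\eps}/H'^2\le p^{5\tau/8}$. For $1\le q<Q$ and every $k$,
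\[
|qX'-kp|\ge p^{1/2+\tau}-QH\ge\tfrac12p^{1/2+\tau}\ge QH'.
\]
So each piece is $\eps$-generic, and Theorem \ref{thm:main} applies to it.
\end{proof}

\end{document}
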